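\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\parskip\medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\tB}{\widetilde B}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{\bf Volume of near-critical clusters of the\\ metric graph Gaussian free field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
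We consider the level sets of the Gaussian free field on the metric graph of $\Z^d$, near the critical level. For every $d\ge3$ other than six, we find the tail of the volume of a finite cluster, uniformly in the level, up to constants in the prefactor and in the exponent. For $d=3,4,5$ this proves a conjecture of Drewitz, Pr\'evost and Rodriguez \cite{DPR5}. We also find the decay of the truncated two-point function for $d\ge4$. In dimension six our bounds match up to logarithms. This gives the susceptibility, gap and correlation length exponents in all the dimensions where they were unknown.

\medskip
MSC 2020 \emph{subject classifications.} Primary 60K35; 60G15; 82B43.
\end{abstract}

\section{Introduction}\label{sec-intro}
This paper is about percolation of the level sets of the Gaussian free field (GFF) on the metric graph of $\Z^d$, $d\ge 3$. Lupu \cite{Lu}, who introduced the model, showed that the critical level is zero and computed the critical two-point function. The critical cluster is now well understood. The law of its capacity is explicit \cite{DPR1}. After the first bounds of Ding and Wirth \cite{DW}, the one-arm probability was determined by Cai and Ding \cite{CD1,CD2} and by Drewitz, Pr\'evost and Rodriguez \cite{DPR3,DPR4}. Its logarithmic correction in the upper critical dimension six is very recent, see Gao \cite{Gao} and Rodriguez, Shi and Zhang \cite{RSZ}. The tail of the critical volume is given in \cite{CD1,DPR5}, and finer properties of critical clusters are the subject of \cite{CD3,DPR6,Zh}.

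Less is known at a small level $a\neq0$. Drewitz, Pr\'evost and Rodriguez \cite{DPR5} proved that the cluster of the origin is finite and has at least $n$ vertices with probability at most $\exp(-ca^2n^{1-2/d})$; see also \cite{PS} for the discrete GFF. For $d=3,4,5$ they obtained a lower bound with $|a|^{1+2/d}$ in place of $a^2$. They conjectured that this lower bound is sharp, which would confirm the value of the gap exponent predicted in \cite{DPR2}. They left the case $d\ge7$ open as well. To our knowledge the gap exponent was not known in any dimension. The susceptibility and the correlation length were known for $d=3$ \cite{DPR2}, and up to logarithms for $d=4$ \cite{DPR3,DPR5}. We answer these questions by a multiscale exponential moment method resembling the one that Asselah and Schapira \cite{AS} devised for critical branching random walk.

Let $\widetilde\Z^d$ be the union of the edges of $\Z^d$, seen as segments. Let $\phi$ be the GFF on $\widetilde\Z^d$, normalised so that $\bE[\phi_x\phi_y]=G(x-y)$ for $x,y\in\Z^d$, where $G$ is the Green's function of simple random walk. We call $\cK^a$ the closure of the component of the origin in $\{\phi>a\}$, which is empty if $\phi_0\le a$. The number of vertices in a set $K$ is denoted by $|K|$. Set
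\[
P_a(n):=\bP(n\le|\cK^a|<\infty),\qquad \kappa:=\frac{d+2}{d-2},\qquad \delta:=\max(\kappa,2).
\]
The notation $P=\Theta(f)\exp(-\Theta(g))$ means that $cfe^{-Cg}\le P\le Cfe^{-cg}$, for positive constants $c,C$ which depend only on $d$.

\begin{theorem}\label{theo.main}
Uniformly in $n\ge1$ and $a\in[-1,1]$,
\begin{equation}\label{main}
P_a(n)=\Theta\big(n^{-1/\delta}\big)\times
\begin{cases}
\exp\big(-\Theta(|a|^{1+2/d}\,n^{1-2/d})\big)&\text{if }d=3,4,5,\\[2pt]
\exp\big(-\Theta(\min\{a^2n,\ |a|^{1+2/d}\,n^{1-2/d}\})\big)&\text{if }d\ge7.
\end{cases}
\end{equation}
\end{theorem}

For $d=3,4,5$, the lower bound is that of \cite[Theorems 1.1 and 1.3]{DPR5}, and the upper bound is the conjectured one. For $d\ge7$ we prove both bounds. The tail then changes from exponential to stretched exponential at $n=|a|^{1-d/2}$.

\begin{corollary}\label{cor.moments}
Assume $d\neq6$, and fix an integer $k\ge1$. Uniformly in $0<|a|\le1$,
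\[
\bE\big[|\cK^a|^k;\ |\cK^a|<\infty\big]\asymp|a|^{1-k\delta}.
\]
\end{corollary}

The susceptibility exponent $\gamma$ and the gap exponent $\Delta$ are defined by writing these moments as $|a|^{-\gamma-(k-1)\Delta+o(1)}$. With Theorem~\ref{theo.six} below for $d=6$, we get
\[
(\gamma,\Delta)=\Big(\frac4{d-2},\frac{d+2}{d-2}\Big)\quad\text{if }3\le d\le6,
\qquad(\gamma,\Delta)=(1,2)\quad\text{if }d\ge6.
\]

\paragraph{Heuristics.}
Moving the level from $0$ to $a$ multiplies the weight of a bounded cluster $K$ by $\exp(-a^2\cp(K)/2)$, where $\cp$ is the capacity. A cluster with $n$ vertices then has two options. It may keep the shape of a critical cluster, whose capacity is $n^{2/\delta}$, and pay $a^2n^{2/\delta}$. Or it may fold into a box of side $R$. To reach the density $n/R^d$, the field has to rise by that amount in the box, which costs $n^2/R^{d+2}$, while the capacity costs $a^2R^{d-2}$. These two terms balance at $R^d=n/|a|$, which is the scenario proposed in \cite{DPR5}.

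The difficulty in the upper bound is that a set of small capacity need not lie in a box, and may have dense parts at many scales. Our scheme avoids enumerating these shapes. As in \cite{AS}, the quantities attached to one scale obey compensated exponential inequalities, and each compensator is controlled by another inequality of the same kind. These are chained along dyadic scales with geometric weights. The resulting moments are close enough to one to retain the polynomial prefactor, by an argument adapted from \cite{AS}. When no exponential moment is finite, a truncation radius is introduced and optimised at the end. Our clusters have no branching structure, so the one-scale inequalities differ from those of \cite{AS}. We compare the mass that the cluster puts in boxes of side $r$ with the variance that its exploration removes from the field at scale $r$. Each controls the other (Lemma~\ref{lem.gauss}), and the variance cancels.

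This leads to an estimate at the critical level. Let $\cC$ be the closure of the component of the origin in $\{\phi\neq0\}$. For $t\ge1$, put $v(t):=t^{\delta/2}$ if $d\neq6$, and $v(t):=t\log(et)$ if $d=6$.

\begin{theorem}\label{theo.crit}
Assume $d\ge3$. There are constants $c,C>0$ and $C_0\ge1$ such that, for $t\ge1$ and $n\ge C_0v(t)$,
\[
\bP\big(|\cC|\ge n,\ \cp(\cC)\le t\big)\le\frac C{\sqrt t}\exp\Big(-c\,\frac{n^2}{t^{\kappa}}\Big).
\]
\end{theorem}

The exponential moment behind this theorem involves the density and the mass of the cluster,
\[
\rho(x):=|\phi_x|\,\mathbf 1\{x\in\cC\}\quad(x\in\Z^d),\qquad M:=\sum_{x\in\Z^d}\rho(x).
\]
For $p\in[-\pi,\pi]^d$, let $\lambda(p):=1-\frac1d\sum_j\cos p_j$. If $f$ has finite support in $\Z^d$, let $\hat f(p):=\sum_xf(x)e^{ip\cdot x}$, and
\[
\cH_R(f):=\frac1{R^4}\int_{[-\pi,\pi]^d}\frac{\lambda(p)^2}{(\lambda(p)+R^{-2})^3}\,|\hat f(p)|^2\,\frac{dp}{(2\pi)^d}.
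\]
So $R^4\cH_R(f)$ is the Green energy of $f$, with the wavelengths above $R$ damped.

\begin{proposition}\label{prop.exp}
Assume $d\ge3$. There are $c,C>0$ such that, for every $R\in\{1,2,4,\dots\}$,
\[
\bE\Big[\exp\Big(c\,\cH_R(\rho)-C\,\frac{v(R^{d-2})}{R^{d+2}}\,M\Big)\Big]\le1.
\]
\end{proposition}

We next consider the truncated two-point function $\tau_a(x):=\bP(x\in\cK^a,\ |\cK^a|<\infty)$. Write $\|\cdot\|$ for the supremum norm on $\R^d$, and let
\[
\xi:=|a|^{-(\delta-1)/2}=\begin{cases}|a|^{-2/(d-2)}&\text{if }d\le6,\\|a|^{-1/2}&\text{if }d\ge6.\end{cases}
\]

\begin{theorem}\label{theo.two}
Assume $d\ge4$ and $d\neq6$. Uniformly in $x\in\Z^d\setminus\{0\}$ and $0<|a|\le1$,
\begin{equation}\label{two}
\tau_a(x)=\Theta\big(\|x\|^{2-d}\big)\exp\big(-\Theta(\|x\|/\xi)\big).
\end{equation}
\end{theorem}

Hence $\xi$ is the correlation length. Its exponent $\nu$ is $2/(d-2)$ below dimension six and $1/2$ above, and $\gamma=2\nu$.

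In dimension six we obtain the three exponents, and the order of $\log P_a(n)$ outside a logarithmic window. We do not identify the exact logarithmic corrections.

\begin{theorem}\label{theo.six}
Assume $d=6$. There are $c,C,q>0$ such that the following hold for $n\ge2$ and $0<|a|\le1$.
\begin{enumerate}
\item One has
\[
\frac c{\sqrt n}\,e^{-Ca^2n}\le P_a(n)\le C\sqrt{\frac{\log n}n}\,\exp\Big(-c\min\Big\{\frac{a^2n}{\log n},(a^2n)^{2/3}\Big\}\Big).
\]
If $a^2n\ge C(\log n)^q$, then $P_a(n)=\exp(-\Theta((a^2n)^{2/3}))$.
\item The lower bound of Corollary~\ref{cor.moments} holds. The upper bound holds with an extra factor $\log^k(e/|a|)$.
\item The lower bound in \eqref{two} holds. The upper bound holds with $\xi\log^q(e/|a|)$ in place of $\xi$.
\end{enumerate}
\end{theorem}

Here is the plan. Section~\ref{sec-notation} states the known results that we use, and Section~\ref{sec-prelim} contains three lemmas. Proposition~\ref{prop.exp} is proved in Section~\ref{sec-exp}, and Theorem~\ref{theo.crit} in Section~\ref{sec-crit}. Sections~\ref{sec-UB} and~\ref{sec-LB} give the upper and lower bounds of Theorem~\ref{theo.main}, and its corollary. Section~\ref{sec-two} is devoted to Theorem~\ref{theo.two}. Each part of Theorem~\ref{theo.six} is proved together with its counterpart in the other dimensions.

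\section{Notation and basic tools}\label{sec-notation}

Constants $c,C$ are positive, depend only on $d$ (and on $k$ for moments), and may change from line to line. We write $f\asymp g$ if $cg\le f\le Cg$. For an integer $r\ge1$, let $B_r:=[-r,r]^d\cap\Z^d$ and $\tB_r:=[-r,r]^d\cap\widetilde\Z^d$. The scalar product of $\ell^2(\Z^d)$ is $\langle\cdot,\cdot\rangle$, and $|\cdot|_1$, $|\cdot|_2$ are the $\ell^1$ and $\ell^2$ norms. Let
\[
Lf(x):=f(x)-\frac1{2d}\sum_{y\sim x}f(y),\qquad\mathcal D(f):=\langle f,Lf\rangle.
\]
The operator $L$ has Fourier symbol $\lambda$, and its inverse is convolution by $G$, which we write $f\mapsto Gf$. Fourier integrals are taken against the uniform probability on $[-\pi,\pi]^d$.

\paragraph{Walks and capacity.}
Let $X$ be Brownian motion on $\widetilde\Z^d$, independent of $\phi$. It starts from the origin under $\bP$, and $\mathbf P_x$ denotes its law when it starts from $x$. Its local times $\ell^y_s$ are normalised by $\mathbf E_x[\ell^y_\infty]=G(x-y)$. The successive vertices that $X$ visits form a simple random walk. The local times spent at a vertex before each step are independent exponential variables of mean one, independent of this walk. Let $H_r$ be the first time at which $\|X\|=r$.

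For a compact set $K$, the capacity $\cp(K)$ is the limit of $\mathbf P_x(X\text{ hits }K)/G(x)$ as $x\to\infty$. It is monotone and subadditive. If $U\subset\Z^d$ is finite, the probability of hitting $U$ is $Ge_U$, where the equilibrium measure $e_U$ has mass $\cp(U)$. Moreover $Ge_U$ has Dirichlet energy $\cp(U)$, and this is the minimal energy of a function which is at least one on $U$ and vanishes at infinity. We shall use the classical bounds (see \cite{LL})
\begin{equation}\label{green}
\begin{gathered}
G(x)\asymp(1+\|x\|)^{2-d},\qquad\cp(\tB_r)\asymp r^{d-2},\\
\max G\mathbf 1_U\le C|U|^{2/d},\qquad\cp(U)\ge c|U|^{1-2/d}.
\end{gathered}
\end{equation}
Suppose that $K$ is compact, connected, and contains a vertex. From any point of $K$, the process $X$ hits $K\cap\Z^d$ with probability at least $1/(2d)$. Hence
\begin{equation}\label{cap.vertex}
\cp(K\cap\Z^d)\le\cp(K)\le2d\,\cp(K\cap\Z^d)\le2d\,|K|.
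\end{equation}

\paragraph{Clusters and loops.}
A \emph{cluster} is the closure of a component of $\{\phi\neq0\}$, and $\cC(y)$ is the cluster of the vertex $y$. By \cite{Lu}, all clusters are bounded, and given $|\phi|$ their signs are independent and uniform. Therefore, for $x\in\Z^d$,
\begin{equation}\label{crit.two}
\bP(x\in\cC)=\bE[\sgn\phi_0\sgn\phi_x]\le CG(x),\qquad\bE[\rho(x)]=\bE[\phi_x\sgn\phi_0]\le CG(x).
\end{equation}
Also by \cite{Lu}, $\phi^2/2$ can be realised as the occupation field of a Poisson process of Brownian loops, the loop soup, whose clusters are those of $\phi$. In particular, monotone functions of $|\phi|$ satisfy the FKG inequality.

Let $\cF$ be the sigma-field generated by $\cC$ and the restriction of $\phi$ to $\cC$. The strong Markov property of the GFF (see \cite{Lu,DPR1}) gives:
\begin{equation}\label{markov}
\text{given $\cF$, the field $(\phi_x)_{x\in\Z^d}$ is Gaussian, with mean $\sgn(\phi_0)\rho$ and covariance $G_\cC$.}
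\end{equation}
Here $G_\cC$ is the Green's function of $X$ killed on $\cC$. One has $G_\cC\le G$ as quadratic forms.

\paragraph{Change of level.}
If $F\ge0$ is a measurable function of compact sets with $F(\varnothing)=0$, then for all $a\in\R$,
\begin{equation}\label{shift}
\bE\big[F(\cK^a);\ |\cK^a|<\infty\big]=\tfrac12\,\bE\big[F(\cC)\,e^{-a^2\cp(\cC)/2}\big].
\end{equation}
This comes from \cite[Section 2]{DPR2}, and we recall why it holds. By monotone convergence, we may assume that $F$ vanishes on the sets not contained in $\tB_{N-1}$. Let $e=e_{B_N}$. The function $Ge$, interpolated linearly, equals one on $\tB_N$. By the Cameron--Martin formula, the left side of \eqref{shift} is
\[
\bE\big[F(\cK^0)\exp\big(-a\langle\phi,e\rangle-a^2\cp(B_N)/2\big)\big].
\]
On $\{\cC\subset\tB_{N-1}\}$ and given $\cF$, the variable $\langle\phi,e\rangle$ is a centered Gaussian of variance $\langle e,G_\cC e\rangle=\cp(B_N)-\cp(\cC)$. Integrating it out gives \eqref{shift}, where the factor $1/2$ comes from the sign of $\phi_0$.

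\paragraph{The spine.}
Dynkin's isomorphism \cite[Chapter 8]{MR} and the independence of the signs give, for $y\in\Z^d$ and measurable $F\ge0$,
\begin{equation}\label{spine}
\bE\big[|\phi_0\phi_y|\,F(|\phi|);\ y\in\cC\big]=\bE\int_0^\infty F\big(\sqrt{\phi^2+2\ell_s}\,\big)\,d\ell^y_s.
\end{equation}
The field on the right is positive on the edges that $X$ has crossed by time $s$. Its cluster of the origin is
\[
\cC_s:=X[0,s]\cup\{\text{clusters of $\phi$ which meet }X[0,s]\}.
\]
This description of a connection by an independent path is due to Werner \cite{We}, who proves a stronger, unweighted identity.

\paragraph{Critical estimates.}
For $t,n\ge1$,
\begin{align}
\bP(\cp(\cC)>t)&\asymp t^{-1/2},\label{cap.tail}\\
\bP(|\cC|\ge n)&\ge cn^{-1/\delta}.\label{vol.tail}
\end{align}
The first is in \cite{DPR1,DPR2}. The second is part of \cite[Theorem 1.1]{DPR5} if $d\le5$, and follows from \eqref{cap.vertex} and \eqref{cap.tail} if $d\ge6$. Next, for $r\ge2$ and some $q_0\ge1$,
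\begin{equation}\label{arm}
\theta(r):=\bP(\cC\not\subset\tB_r)\le C\times
\begin{cases}
r^{-(d-2)/2}&\text{if }d\le5,\\
r^{-2}(\log r)^{q_0}&\text{if }d=6,\\
r^{-2}&\text{if }d\ge7.
\end{cases}
\end{equation}
The three lines come from \cite[Theorem 1.1]{CD2}, from \cite{Gao,RSZ}, and from \cite{CD1} respectively. The middle one is used only for Theorem~\ref{theo.six}, in which we take $q=3q_0$. Finally, if $d\le5$ and $R\ge r\ge1$, then by \cite[Theorem 1.2]{CD2},
\begin{equation}\label{crossing}
\bP(\text{some cluster meets $\tB_r$ and leaves $\tB_R$})\le C(r/R)^{(d-2)/2}.
\end{equation}

\section{Preliminary results}\label{sec-prelim}

\subsection{Exponential moments for a conditional mean}
By convexity, if $w_i\ge0$ and $\sum_iw_i\le1$, then
\begin{equation}\label{convex}
\bE[e^{Y_i}]\le1\text{ for all }i\quad\Longrightarrow\quad\bE\big[e^{\sum_iw_iY_i}\big]\le1.
\end{equation}
The next lemma can be seen as a multidimensional substitute for the exploration martingale of \cite{LW,DW}. Its constant does not depend on $N$, and this is what spares us a union bound over the location of the cluster.

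\begin{lemma}\label{lem.gauss}
There is an absolute constant $c_*>0$ with the following property. Let $\zeta$ be a standard Gaussian vector in $\R^N$. Let $\mathcal G$ be a sigma-field such that, given $\mathcal G$, the vector $\zeta$ is Gaussian with mean $m$ and covariance $\Sigma\le I$. Then
\[
\bE\big[\exp\big(c_*|m|_2^2-|m|_1\big)\big]\le1.
\]
\end{lemma}

\begin{proof}
Put $\eta:=\zeta-m$ and $T:=\operatorname{tr}(I-\Sigma)$. We show that, for an absolute constant $c_0>0$,
\begin{equation}\label{two.sided}
\bE\big[\exp\big(\tfrac14|m|_2^2-\tfrac12T\big)\big]\le1\qquad\text{and}\qquad\bE\big[\exp\big(c_0T-|m|_1\big)\big]\le1.
\end{equation}
To conclude from there, choose $\alpha\in(0,1)$ with $\alpha/2=(1-\alpha)c_0$, and apply \eqref{convex} with weights $\alpha$ and $1-\alpha$. The terms in $T$ cancel, and the lemma holds with $c_*=\alpha/4$.

Given $\mathcal G$, the vector $\eta$ is symmetric. Hence
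\begin{align*}
\bE\big[e^{|\zeta|_2^2/4}\mid\mathcal G\big]
&=e^{|m|_2^2/4}\,\bE\big[\cosh(m\cdot\eta/2)\,e^{|\eta|_2^2/4}\mid\mathcal G\big]
\ge e^{|m|_2^2/4}\det(I-\Sigma/2)^{-1/2}\\
&=2^{N/2}e^{|m|_2^2/4}\det\big(I+(I-\Sigma)\big)^{-1/2}\ge2^{N/2}e^{|m|_2^2/4-T/2}.
\end{align*}
The left side has expectation $2^{N/2}$, which proves the first inequality in \eqref{two.sided}.

For the second, let $s$ be the hitting time of $1$ by a standard Brownian motion, so that $e^{-|x|}=E[e^{-sx^2/2}]$ for all real $x$. Let $S$ be a diagonal matrix whose entries are independent copies of $s$, and set $\omega(u):=E[(1+su)^{-1/2}]$. A positive definite matrix has determinant at most the product of its diagonal entries. Therefore
\begin{equation}\label{sidak}
\bE\big[e^{-|\eta|_1}\mid\mathcal G\big]=E\big[\det(I+S^{1/2}\Sigma S^{1/2})^{-1/2}\big]\ge\prod_{i=1}^N\omega(\Sigma_{ii}),
\end{equation}
where $E$ integrates over $S$ only. (This is a case of \v Sid\'ak's inequality \cite{Si}.) The function $\omega$ is a mixture of log-convex functions, so it is log-convex. It follows that $\omega(u)\ge\omega(1)e^{c_0(1-u)}$ for $u\ge 0$, with $c_0:=-\omega'(1)/\omega(1)>0$. Since $|\zeta|_1\le|m|_1+|\eta|_1$, \eqref{sidak} gives
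\[
\bE\big[e^{-|\zeta|_1}\mid\mathcal G\big]\ge\omega(1)^N\exp\big(c_0T-|m|_1\big).
\]
The left side has expectation $\omega(1)^N$, and the second inequality in \eqref{two.sided} follows.
\end{proof}

\subsection{Energy on a set of small capacity}
The following lemma is deterministic, and makes no assumption on the diameter of $K$.

\begin{lemma}\label{lem.energy}
Let $R\ge1$, and let $K\subset\Z^d$ be a finite set with $\cp(K)\le R^{d-2}$. For any $\mu\ge0$ supported on $K$,
\[
\cH_R(\mu)\ge c\,\frac{|\mu|_1^2}{R^{d+2}}.
\]
\end{lemma}

\begin{proof}
Let $h:=Ge_K$ and $g:=(2h-1)_+$. Then $0\le g\le1$, $g=1$ on $K$, and $\mathcal D(g)\le4\mathcal D(h)\le4R^{d-2}$. The support $U$ of $g$ is finite, and $2h\ge1$ on $U$. Thus $\cp(U)\le4R^{d-2}$, and \eqref{green} gives
\[
|U|\le CR^d,\qquad\max Gg\le C_1R^2.
\]
Set $\eps:=1/(2C_1R^2)$ and $f:=(L+\eps)^{-1}g$. One has $0\le f\le Gg$, and so $Lf=g-\eps f\ge1/2$ on $K$. By Parseval's identity and the Cauchy--Schwarz inequality,
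\[
\frac{|\mu|_1^2}4\le\langle\mu,Lf\rangle^2=\Big|\int\frac{\lambda}{\lambda+\eps}\,\overline{\hat\mu}\,\hat g\,\Big|^2
\le\int\frac{\lambda^2}{(\lambda+\eps)^3}|\hat\mu|^2\times\int(\lambda+\eps)|\hat g|^2.
\]
The first integral is at most $CR^4\cH_R(\mu)$. The second equals $\mathcal D(g)+\eps|g|_2^2\le CR^{d-2}$.
\end{proof}

\subsection{From volume to mass}
\begin{lemma}\label{lem.mass}
There is $\eps_0>0$ such that $\bP(|\cC|\ge n,\ M\le\eps_0n)\le e^{-n}$, for every integer $n\ge1$.
\end{lemma}

\begin{proof}
On this event, there is a connected set $U\subset\Z^d$ containing the origin, with $|U|=n$ and $\sum_{x\in U}|\phi_x|\le\eps_0n$. There are at most $C^n$ possible sets $U$. The conditional variance of $\phi_x$ given the field at all other vertices is one, so the density of $(\phi_x)_{x\in U}$ is bounded by one. The $\ell^1$ ball of radius $\eps_0n$ in $\R^n$ has volume $(2\eps_0n)^n/n!\le(2e\eps_0)^n$. The probability is thus at most $(2eC\eps_0)^n$.
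\end{proof}

\section{Proof of Proposition~\ref{prop.exp}}\label{sec-exp}

\paragraph{One scale.}
Fix a smooth even function $\chi:\R^d\to[0,1]$, supported in $(-\frac12,\frac12)^d$, with $\chi(0)=1$. For an integer $r\ge1$ and $x\in\Z^d$, let $\chi_r(x):=\chi(x/r)$. In particular $\chi_1$ is the indicator of the origin. Taylor's formula and Riemann sums give
\begin{equation}\label{bump}
\sigma_r^2:=\mathcal D(\chi_r)\asymp r^{d-2},\qquad|L\chi_r|_1\le Cr^{d-2},\qquad|\chi_r|_1\asymp r^d.
\end{equation}
As $\hat\chi_r(p)=\sum_x\chi_r(x)\cos(p\cdot x)$, we also have
\begin{equation}\label{bump.fourier}
\hat\chi_r(p)\ge cr^d\qquad\text{if }r|p|_1\le1\text{, or if }r=1.
\end{equation}
For $z\in\Z^d$, define
\[
\zeta_z:=\sigma_r^{-1}\big\langle\phi,L\chi_r(\cdot-z)\big\rangle,\qquad m_r(z):=\sigma_r^{-1}\,\big((L\chi_r)*\rho\big)(z).
\]
The covariance of $\zeta_z$ and $\zeta_{z'}$ is $\sigma_r^{-2}\langle\chi_r(\cdot-z),L\chi_r(\cdot-z')\rangle$. It equals one if $z=z'$, and zero if $\|z-z'\|\ge2r$. So when $z$ ranges over a finite subset of a coset of $2r\Z^d$, the $\zeta_z$ form a standard Gaussian vector. By \eqref{markov}, given $\cF$ this vector is Gaussian, with mean $\sgn(\phi_0)m_r$ and covariance at most the identity. Lemma~\ref{lem.gauss} applies to it.

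Since $m_r$ has finite support almost surely, Fatou's lemma extends the conclusion to the whole coset. We then average over the $(2r)^d$ cosets, using \eqref{convex}, and get
\[
\bE\Big[\exp\Big((2r)^{-d}\big(c_*|m_r|_2^2-|m_r|_1\big)\Big)\Big]\le1.
\]
By \eqref{bump}, $|m_r|_1\le Cr^{(d-2)/2}M$. Parseval's identity now gives $\bE[e^{Y_r}]\le1$, where
\begin{equation}\label{one.scale}
Y_r:=c\,r^{2-2d}\int\lambda^2\,\hat\chi_r^2\,|\hat\rho|^2-C\,r^{-(d+2)/2}M.
\end{equation}

\paragraph{All scales up to $R$.}
Let $r$ range over $\{1,2,4,\dots,R\}$, and set $w_r:=\frac12(r/R)^4$. These weights sum to less than one, so $\bE[\exp(\sum_rw_rY_r)]\le1$ by \eqref{convex}. We bound the two parts of $\sum_rw_rY_r$ separately.

Given $p$, let $r$ be the largest of these scales with $r|p|_1\le1$, or $r=1$ if there is none. Since $\lambda(p)\asymp|p|_1^2$, we have $r^{-2}\le C(\lambda(p)+R^{-2})$. By \eqref{bump.fourier}, this scale alone contributes
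\[
w_r\,r^{2-2d}\,\hat\chi_r(p)^2\ge c\,\frac{r^6}{R^4}\ge\frac c{R^4(\lambda(p)+R^{-2})^3}.
\]
The positive terms in $\sum_rw_rY_r$ therefore add up to at least $c\cH_R(\rho)$.

For the negative terms, write
\[
\sum_rw_r\,r^{-(d+2)/2}=\frac1{2R^4}\sum_rr^{(6-d)/2}.
\]
The last sum has order $R^{(6-d)/2}$ if $d\le5$, order $\log(eR)$ if $d=6$, and order one if $d\ge7$. In each case the right side is at most $Cv(R^{d-2})/R^{d+2}$, and the proposition follows. \hfill$\square$

\section{Proof of Theorem~\ref{theo.crit}}\label{sec-crit}
Let $R\ge1$ be the smallest power of two with $R^{d-2}\ge t$. Then $R^{d+2}\asymp t^\kappa$ and $v(R^{d-2})\asymp v(t)$. Proposition~\ref{prop.exp} gives $\bE[e^Y]\le1$, for
\[
Y:=c\,\cH_R(\rho)-bM,\qquad b:=C\,v(t)\,t^{-\kappa}.
\]
Consider the event $\mathcal A:=\{M\ge\eps_0n,\ \cp(\cC)\le t\}$. On $\mathcal A$, Lemma~\ref{lem.energy} gives $Y\ge t^{-\kappa}M(cM-Cv(t))$. Note that $v(t)^2\ge t^\kappa$. So if $C_0$ is large enough and $n\ge C_0v(t)$, then
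\[
Y\ge c_1n^2/t^\kappa\ge1\qquad\text{on }\mathcal A,
\]
with $c_1$ independent of $C_0$.

To get the prefactor, we use that the bound on $\bE[e^Y]$ is exactly one. Since $Y\ge-bM$,
\[
\bE\big[(e^Y-1)_+\big]\le\bE\big[(1-e^Y)_+\big]\le\bE[\min(1,bM)].
\]
As $e^y-1\ge e^y/2$ for $y\ge1$, Markov's inequality yields
\begin{equation}\label{A.bound}
\bP(\mathcal A)\le2\,\bE[\min(1,bM)]\,\exp(-c_1n^2/t^\kappa).
\end{equation}
If $d\le5$, then $b\asymp R^{-(d+2)/2}$, and by \eqref{crit.two} and \eqref{arm},
\[
\bE[\min(1,bM)]\le\theta(2R)+b\sum_{x\in B_{2R}}\bE[\rho(x)]\le CR^{-(d-2)/2}\le Ct^{-1/2}.
\]
If $d\ge6$, we bound this expectation by one. In that case $n^2/t^\kappa\ge v(t)^2/t^\kappa\ge c\log^2(et)$, so half of the exponent in \eqref{A.bound} provides a factor $Ct^{-1/2}$. Thus in every dimension,
\[
\bP(\mathcal A)\le Ct^{-1/2}\exp(-cn^2/t^\kappa).
\]

By Lemma~\ref{lem.mass}, the probability in the theorem is at most $\bP(\mathcal A)+e^{-n}$. By \eqref{green}, it vanishes unless $t\ge cn^{1-2/d}$, and in that case $n^2/t^\kappa\le Cn$. Also $t\le v(t)\le n$. So $e^{-n}\le Ct^{-1/2}\exp(-cn^2/t^\kappa)$, which completes the proof. \hfill$\square$

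\section{Proof of Theorem~\ref{theo.main}: upper bounds}\label{sec-UB}
Here $d\ge3$ is arbitrary. We may assume $n\ge C_0$, since the bounds are trivial for bounded $n$. Define $t_n\ge1$ and $t_*\in[1,\infty]$ by
\[
C_0\,v(t_n)=n,\qquad t_*:=(n/|a|)^{1-2/d},
\]
and let $J:=|a|^{1+2/d}n^{1-2/d}$. If $a\neq0$, then $a^2t_*=n^2/t_*^\kappa=J$.

We truncate the capacity at $t:=\min(t_n,t_*)$. Since $t\le t_*$, one has $n^2/t^\kappa\ge a^2t$. By \eqref{shift}, \eqref{cap.tail} and Theorem~\ref{theo.crit},
\[
2P_a(n)\le\bP\big(|\cC|\ge n,\ \cp(\cC)\le t\big)+e^{-a^2t/2}\,\bP\big(\cp(\cC)>t\big)\le Ct^{-1/2}e^{-ca^2t}.
\]
Suppose that $t=t_*<t_n$. As $n^2\ge v(t_n)^2\ge t_n^\kappa$, we have $(t_n/t)^\kappa\le n^2/t^\kappa=a^2t$. So we can replace $t^{-1/2}$ by $t_n^{-1/2}$, after changing the constants. In both cases,
\begin{equation}\label{UB}
P_a(n)\le C\,t_n^{-1/2}\exp\big(-c\min\{a^2t_n,J\}\big).
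\end{equation}

If $d\ge7$, then $t_n\asymp n$, and \eqref{UB} is the claimed bound. If $d\le5$, then $t_n\asymp n^{2/\kappa}$. Either $t_*\le t_n$, and the minimum in \eqref{UB} is $J$; or $t_*>t_n$, and $J\le n^2/t_n^\kappa\le C$. Either way $P_a(n)\le Cn^{-1/\kappa}e^{-cJ}$, as claimed. If $d=6$, then $t_n\asymp n/\log n$ and $J=(a^2n)^{2/3}$, and \eqref{UB} gives the upper bounds in the first part of Theorem~\ref{theo.six}. \hfill$\square$

\section{Proof of Theorem~\ref{theo.main}: lower bounds}\label{sec-LB}
For $d\le5$ the lower bound is in \cite{DPR5}. (The field there is $\phi/\sqrt{2d}$, so their range of levels contains ours.) For $d\ge6$ we realise the two scenarios of the introduction. By \eqref{shift}, $P_a(n)$ is even in $a$. We take $a\ge0$, so that $\cK^a$ is bounded.

\subsection{Critical shape}
By \eqref{cap.tail} and \eqref{vol.tail}, if $A$ is a large enough constant, then
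\[
\bP\big(|\cC|\ge n,\ \cp(\cC)\le An^{2/\delta}\big)\ge cn^{-1/\delta}.
\]
With \eqref{shift}, this gives in every dimension
\begin{equation}\label{LB.crit}
P_a(n)\ge c\,n^{-1/\delta}\exp(-Ca^2n^{2/\delta}).
\end{equation}

\subsection{Folding}
In high dimension a box is crossed by many large clusters, and these have to be joined into a single one. We do this with the spine, which we force to perform waves between two concentric boxes, as the branching walk does in the lower bound of \cite{AS}. The level is then changed by a shift of the field, as in \cite{DPR5}.

\begin{proposition}\label{prop.fold}
There is $c_2\in(0,1)$ such that the following holds. Let $0<a\le1$, and let $r\ge2$ and $n\ge1$ be integers with $\theta(r)\le c_2a$ and $n\le c_2ar^d$. Then
\[
P_a(n)\ge r^{-C}\exp(-Ca^2r^{d-2}).
\]
\end{proposition}

\begin{proof}
In a \emph{wave}, $X$ first runs until $\|X\|=3r$, and then until $\|X\|\in\{r,4r\}$. The wave succeeds if it ends with $\|X\|=r$. Given its first part, this has probability at least $c$. Let $k:=\lceil a^2r^{d-2}\rceil$, and let $W$ be the event that the first $k$ waves succeed. Then $\bP(W)\ge e^{-Ck}$.

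We first bound from below the probability that the waves hit a given set $U\subset B_{2r}$. The Green's function of the walk killed at time $H_{3r}$ is at least $cr^{2-d}$ on $B_r\times B_{2r}$. By the last exit decomposition, from any point of $B_r$, the first part of a wave hits $U$ with probability at least $cr^{2-d}\cp(U)$.

Conditioning on $W$ changes this by a constant factor only. Indeed, the probability that $j$ successive waves succeed is a harmonic function of the starting point in $B_{3r-1}$. By Harnack's inequality, its values on $B_r$ are within a constant factor of each other, uniformly in $j$. So the probability of completing $W$, from the end of the first part of a wave, depends on that endpoint only up to a constant factor. Hence, given $W$ and the previous waves, each of the $k$ waves hits $U$ with probability at least $cr^{2-d}\cp(U)$. Therefore
\begin{equation}\label{wave.hit}
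\bP(\text{the $k$ waves hit }U\mid W)\ge1-\exp\big(-ca^2\cp(U)\big).
\end{equation}

Let $N$ be the number of $y\in B_r$ such that $\cC(y)\subset y+\tB_r$, and the $k$ waves hit a vertex of $\cC(y)$. If $c_2$ is small, \eqref{cap.tail} gives
\[
\bP\big(\cC(y)\subset y+\tB_r,\ \cp(\cC(y))>a^{-2}\big)\ge ca-\theta(r)\ge ca/2.
\]
Since $X$ and $\phi$ are independent, \eqref{cap.vertex} and \eqref{wave.hit} show that $\bE[N\mid W]\ge c'ar^d$, with $c'$ independent of $c_2$. We take $c_2\le c'/2$. As $N\le|B_r|$, it follows that $\bP(N\ge n\mid W)\ge ca$.

Let $\mathcal E$ be the event that the component of the origin in $\{\phi\neq0\}\cap\tB_{4r}$ has at least $n$ vertices. On $W\cap\{N\ge n\}$, the field $\sqrt{\phi^2+2\ell_s}$ satisfies $\mathcal E$ for all $s$ after the $k$-th wave. That wave ends at a vertex of $B_r$, where $X$ then spends an expected local time at least one. We sum \eqref{spine} over $y\in B_r$ and use the Cauchy--Schwarz inequality, to get
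\[
ca\,e^{-Ck}\le\bP(W,\ N\ge n)\le\sum_{y\in B_r}\bE\big[|\phi_0\phi_y|;\ \mathcal E\big]\le Cr^d\,\bP(\mathcal E)^{1/2}.
\]
Our hypothesis on $n$ forces $a\ge r^{-d}$. Thus $\bP(\mathcal E)\ge r^{-C}\exp(-Ca^2r^{d-2})$.

Finally, define $\mathcal E^a$ in the same way as $\mathcal E$, with $\{\phi>a\}$ in place of $\{\phi\neq0\}$. Let $e=e_{B_{4r}}$. By symmetry, the Cameron--Martin formula and the Cauchy--Schwarz inequality,
\[
\tfrac12\bP(\mathcal E)=\bP(\mathcal E^0)=\bE\big[\exp\big(a\langle\phi,e\rangle-a^2\cp(B_{4r})/2\big);\ \mathcal E^a\big]\le\bP(\mathcal E^a)^{1/2}\exp\big(a^2\cp(B_{4r})/2\big).
\]
Since $\mathcal E^a$ implies $|\cK^a|\ge n$, the proposition follows.
\end{proof}

\subsection{Conclusion}
Assume $d\ge7$, and recall that $J=a^{1+2/d}n^{1-2/d}$. If $a^2n\le J$, the lower bound in \eqref{main} is \eqref{LB.crit}. Otherwise $a>0$ and $n>a^{1-d/2}$. Take $r:=\lceil A(n/a)^{1/d}\rceil$, where $A$ is a large constant. Then $r\ge Aa^{-1/2}$, so by \eqref{arm} both hypotheses of Proposition~\ref{prop.fold} hold. It gives $P_a(n)\ge r^{-C}e^{-CJ}$. In this regime $r\le Cn^{1/(d-2)}$ and $J\ge n^{(d-6)/(d-2)}$, so that $r^{-C}\ge ce^{-J}$. This ends the proof of Theorem~\ref{theo.main}.

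Assume now $d=6$. The first lower bound of Theorem~\ref{theo.six} is \eqref{LB.crit}. Suppose that $a^2n\ge C(\log n)^{3q_0}$ with $C$ large, and take the same $r$. Then $\log r\le C'\log n$ and $ar^2\ge(a^2n)^{1/3}$, so \eqref{arm} again gives $\theta(r)\le c_2a$. Since $J=(a^2n)^{2/3}\ge\log n$, Proposition~\ref{prop.fold} yields $P_a(n)\ge e^{-CJ}$. This ends the proof of the first part of Theorem~\ref{theo.six}. \hfill$\square$

\begin{proof}[Proof of Corollary~\ref{cor.moments} and of the second part of Theorem~\ref{theo.six}]
The $k$-th moment is at least $n^kP_a(n)$ for any $n$. The lower bound follows from \eqref{LB.crit} with $n=\lceil|a|^{-\delta}\rceil$.

The moment is at most $k\sum_{n\ge1}n^{k-1}P_a(n)$. One has $J\ge(|a|^\delta n)^{1-2/d}$, because $\delta\ge\kappa$. Also $y\ge y^{1-2/d}-1$ for $y\ge0$. So if $d\neq6$, Theorem~\ref{theo.main} gives
\[
P_a(n)\le Cn^{-1/\delta}\exp\big(-c(|a|^\delta n)^{1-2/d}\big),
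\]
and the sum is at most $C|a|^{1-k\delta}$. If $d=6$, we get in the same way $P_a(n)\le Ct^{-1/2}\exp(-c(a^2t)^{2/3})$, with $t=n/\log(en)$. The sum is then at most
\[
C\int_1^\infty(t\log(et))^k\,t^{-3/2}\,e^{-c(a^2t)^{2/3}}\,dt\le C|a|^{1-2k}\log^k(e/|a|).\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{theo.two}}\label{sec-two}
In this section $d\ge4$, and we include $d=6$. By \eqref{shift} and \eqref{spine},
\begin{equation}\label{tau.spine}
2\tau_a(x)=\bE\int_0^\infty\frac{\exp(-a^2\cp(\cC_s)/2)}{\sqrt{(\phi_0^2+2\ell^0_s)(\phi_x^2+2\ell^x_s)}}\,d\ell^x_s.
\end{equation}

\subsection{Upper bound}
We show that the spine collects a capacity of order $a^{-2}$ in each shell of width $\xi$ that it crosses. Consider the clusters formed by those loops of the soup which are contained in $\tB_{2r}$. Let $D(r)$ be the union of $X[0,H_{2r}]$ and of those of these clusters that it meets. Put $\bar\xi:=\xi$ if $d\neq6$, and $\bar\xi:=\xi\log^{q_0/2}(e/|a|)$ if $d=6$.

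\begin{lemma}\label{lem.shell}
For every $0<|a|\le1$, there is an integer $r\in[\bar\xi,C\bar\xi]$ such that
\[
\bP\big(\cp(D(r))\ge ca^{-2}\big)\ge c\,(\xi/r)^4.
\]
\end{lemma}

\begin{proof}
Since $D(r)$ contains the origin, we may assume that $|a|$ is small. Let $n:=\lceil|a|^{-\delta}\rceil$. There are constants $\eps,c_3>0$ such that, with $t:=\eps n^{2/\delta}$,
\[
\bP\big(|\cC|\ge n,\ \cp(\cC)>t\big)\ge4c_3|a|.
\]
For $d\ge6$, this follows from \eqref{cap.vertex} and \eqref{cap.tail}. For $d\le5$, Theorem~\ref{theo.crit} gives
\[
\bP\big(|\cC|\ge n,\ \cp(\cC)\le t\big)\le C\eps^{-1/2}\exp(-c\eps^{-\kappa})\,n^{-1/\delta},
\]
and for small $\eps$ this is less than half of the lower bound \eqref{vol.tail}.

We discard three events, each of probability at most $c_3|a|$. The first is $\{\cC\not\subset\tB_r\}$, with $r=\lceil A\bar\xi\rceil$ and $A$ large; here we use \eqref{arm}. The second is $\{|\cC|\ge n,\ M\le\eps_0n\}$, by Lemma~\ref{lem.mass}. The third is $\{|\phi_0|\le\eta,\ \cp(\cC)>t\}$ with $\eta$ small, whose probability is at most $C\eta t^{-1/2}$ by the FKG inequality. On the remaining event $|\phi_0|M\ge\eta\eps_0n$. Hence
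\[
\bE\big[|\phi_0|M;\ \cC\subset\tB_r,\ \cp(\cC)>t\big]\ge c|a|n\ge c\,\xi^2.
\]

We rewrite the left side by summing \eqref{spine} over $y\in\Z^d$. If $\cC_s\subset\tB_r$, then $s<H_{2r}$ and $\cC_s\subset D(r)$. Therefore
\[
c\,\xi^2\le\bE\Big[\sum_{y\in\Z^d}\ell^y_{H_{2r}};\ \cp(D(r))>t\Big].
\]
The sum of local times is the exit time of a continuous time simple random walk, and its second moment is at most $Cr^4$. We conclude by the Cauchy--Schwarz inequality, since $t\ge\eps a^{-2}$.
\end{proof}

Fix $r$ as in the lemma. If $\|x\|<40r$, the upper bound follows from \eqref{crit.two} and \eqref{shift}. Otherwise, let $k:=\lfloor\|x\|/(20r)\rfloor-1\ge\|x\|/(60r)$. For $1\le i\le k$, let $z_i$ be the position of $X$ at time $H_{10ri}$. Define $D_i$ in the same way as $D(r)$, from the path after that time and the loops contained in $z_i+\tB_{2r}$.

The piece of path used for $D_i$ ends before $H_{10r(i+1)}$. The loops used for $D_i$ lie in the shell $\{|\,\|z\|-10ri\,|\le2r\}$, and these shells are disjoint. By the strong Markov property, the variables $\cp(D_i)$ are independent copies of $\cp(D(r))$, and they are independent of $\ell^0_{H_{10r}}$.

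Capacities add up along such a chain of boxes, a fact also used in \cite{DPR2,GRS}. To see it, let $U_i:=D_i\cap\Z^d$, $U:=\bigcup_iU_i$ and $\mu:=\sum_ie_{U_i}$. For $y\in U_j$, since $d\ge4$,
\[
G\mu(y)\le1+C\sum_{i\neq j}\frac{r^{d-2}}{(r|i-j|)^{d-2}}\le C.
\]
Thus $\sum_i\cp(U_i)=\langle\mu,Ge_U\rangle=\langle G\mu,e_U\rangle\le C\cp(U)$. The measure $d\ell^x_s$ only charges times $s>H_{10r(k+1)}$. For these times $U\subset\cC_s$, and \eqref{cap.vertex} gives $\cp(\cC_s)\ge c\sum_i\cp(D_i)$.

We insert this in \eqref{tau.spine}, and drop $\phi_0^2$ and $\phi_x^2$ from the denominator. This yields
\[
2\tau_a(x)\le\bE\Big[(\ell^0_{H_{10r}})^{-1/2}\;\prod_{i=1}^ke^{-ca^2\cp(D_i)}\;(\ell^x_\infty)^{1/2}\Big].
\]
At time $H_{10r(k+1)}$, the path is at distance at least $\|x\|/2$ from $x$. Given the loops and the path up to that time, the last factor has expectation at most $C\|x\|^{2-d}$. The variable $\ell^0_{H_{10r}}$ is exponential with mean at least one, so the first factor has bounded expectation. Lemma~\ref{lem.shell} then gives
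\[
\tau_a(x)\le C\|x\|^{2-d}\big(1-c(\xi/r)^4\big)^k\le C\|x\|^{2-d}\exp\Big(-c\,\frac{\xi^4}{\bar\xi^{\,5}}\,\|x\|\Big).
\]
This is the upper bound in Theorem~\ref{theo.two}, and in the third part of Theorem~\ref{theo.six}.

\subsection{Lower bound}
Here we force the spine to travel fast along a tube. Let $C_2$ be a large constant. Consider the event that the walk hits $x$ within $C_2\xi(\xi+\|x\|)$ steps, and until then stays within distance $C_2\xi$ of the segment $[0,x]$. Its probability is at least
\begin{equation}\label{tube}
c\,\|x\|^{2-d}\exp(-C\|x\|/\xi).
\end{equation}
Indeed, by the invariance principle the walk advances by $\xi$ along the tube in $O(\xi^2)$ steps, with probability at least $c$. From distance $1\le h\le C\xi$ to $x$, it hits $x$ in $O(\xi^2)$ steps without leaving the tube, with probability at least $ch^{2-d}$.

By the last exit decomposition at the origin, we lose a factor at most $G(0)$ if we also forbid returns to the origin before $x$ is hit. We lose another constant factor if we ask that the local time at the origin before the first step be at most one. On the resulting event, we keep in \eqref{tau.spine} only the times $s$ between the first visit to $x$ and the next step of the walk, with $\ell^x_s\le1$. These times have expected $d\ell^x$-measure at least $1/2$.

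Fix such a path $X[0,s]$. The integrand in \eqref{tau.spine} is at least
\[
e^{-a^2\cp(\cC_s)/2}\,(\phi_0^2+2)^{-1/2}(\phi_x^2+2)^{-1/2},
\]
and the three factors are decreasing functions of $|\phi|$. By the FKG inequality and \eqref{tube}, it is enough to prove that
\begin{equation}\label{goal.LB}
\bE\big[e^{-a^2\cp(\cC_s)/2}\mid X\big]\ge\exp\big(-C(1+\|x\|/\xi)\big).
\end{equation}

Assume first $d\le5$. Cover the path by at most $C(1+\|x\|/\xi)$ lattice translates of $\tB_{\lceil\xi\rceil}$. By \eqref{crossing}, with probability at least $1/2$, the clusters which meet a given translate all stay within distance $C\xi$ of it. These are decreasing events, so they all hold with probability at least $\exp(-C(1+\|x\|/\xi))$. When they do, $\cp(\cC_s)\le C(1+\|x\|/\xi)\xi^{d-2}$. Since $a^2\xi^{d-2}=1$, \eqref{goal.LB} follows.

Assume now $d\ge6$. Let $V$ be the set of vertices visited by time $s$, together with their neighbours, so that $|V|\le C\xi(\xi+\|x\|)$. A cluster which meets the path either contains a vertex of $V$, or lies in an edge adjacent to one. Hence
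\[
\cp(\cC_s)\le\sum_{y\in V}\big(C+\cp(\cC(y))\big).
\]
By \eqref{shift} at level $|a|$, one has $\bE[e^{-a^2\cp(\cC)/2}]=2\bP(\phi_0>|a|)\ge e^{-C|a|}$. The FKG inequality then bounds the left side of \eqref{goal.LB} from below by $e^{-C|a||V|}$. As $|a|=\xi^{-2}$, this proves \eqref{goal.LB}. The proofs of Theorems~\ref{theo.two} and~\ref{theo.six} are complete. \hfill$\square$

\end{document}
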